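\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{a4wide}
\usepackage{hyperref}

\def\m{\mathfrak{m}}
\def\ga{\mathfrak{a}}
\def\gJ{\mathfrak{J}}
\def\T{\mathbf{T}}
\def\HH{\mathbf{H}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\PP{\mathbf{P}}
\def\ee{\mathbf{e}}
\def\OL{\mathcal{O}}
\def\OS{\mathscr{O}}
\def\KK{\mathscr{K}}
\def\EE{\mathscr{E}}
\def\WW{\mathscr{W}}
\def\M{\mathcal{M}}
\def\Frob{\mathrm{Frob}}
\def\Nm{\mathrm{Nm}}
\def\univ{\mathrm{univ}}
\def\chibar{\overline{\chi}}
\def\rhobar{\overline{\rho}}
\def\Kbar{\overline{K}}

\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Fitt{Fitt}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Cl{Cl}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\lcm{lcm}
\DeclareMathOperator\diag{diag}

\newtheorem{theorem}{Theorem}[section]
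\newtheorem{df}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Unramified Eisenstein pseudo-representations have weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For odd~$p$, we prove an integral $R=\T$ theorem for Katz modular forms of weight one at Eisenstein maximal ideals, with no hypothesis on class groups. It follows that every odd, residually reducible determinant (pseudo-representation) of~$G_{\Q}$ of degree two over a finite local $\Z_p$-algebra which is unramified at~$p$ is modular of weight one.
\end{abstract}
\maketitle
{\footnotesize
\tableofcontents
}

\section{Introduction}

Fix an odd prime~$p$ and a finite extension~$K$ of~$\Q_p$, with integers~$\OL$, uniformizer~$\varpi$, and residue field~$k$. For~$N\ge 5$ prime to~$p$, write~$\T(N)$ for the $\OL$-algebra of endomorphisms of
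$$H^0(X_1(N),\omega\otimes K/\OL)$$
generated by the diamond operators and the Hecke operators~$T_v$ (for primes~$v\nmid N$) and~$U_v$ (for~$v\mid N$). This ring is a finitely generated $\OL$-module. It has torsion exactly when some form of weight one over~$k$ fails to lift to characteristic zero. Write~$G_{\Q,N}$ for the largest quotient of~$G_{\Q}$ which is unramified away from~$N\infty$. Calegari and Specter~\cite[Theorem~1.1]{CS} constructed a continuous determinant\footnote{in the sense of Chenevier~\cite{Che}. As~$p$ is odd, this is the same as a pseudo-character~$T$ of dimension two, with $2D(g)=T(g)^2-T(g^2)$. It is \emph{odd} if~$D$ takes the value~$-1$ on complex conjugation.} $(T,D):G_{\Q,N}\to\T(N)$ of degree two such that
\begin{equation}\label{eq:det}
T(\Frob_v)=T_v,\qquad D(\Frob_v)=\langle v\rangle
\end{equation}
for every prime~$v\nmid N$, the prime~$p$ among them. Reciprocity predicts the converse: every odd determinant of degree two which is unramified at~$p$ should come from weight one. We prove this when the residual determinant is reducible.

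Let~$\chibar:G_{\Q}\to k^{\times}$ be an odd character of conductor~$N_\chi$ prime to~$p$, with Teichm\"uller lift~$\chi$. Let~$\Sigma$ be any finite set of primes not containing~$p$, and put
$$N_1=\prod_{v\in\Sigma}v,\qquad N_2=\lcm(N_\chi,N_1),\qquad N=N_1N_2 .$$
We assume that~$N\ge5$, which only excludes~$\Sigma=\emptyset$ with~$N_\chi=3$ or~$4$. Let~$\m\subset\T(N)$ be the ideal generated by~$\varpi$ and the elements
$$T_v-1-\chi(v),\ \ \langle v\rangle-\chi(v)\quad (v\nmid N),\qquad U_v\quad(v\in\Sigma),\qquad U_v-1\quad(v\mid N,\ v\notin\Sigma).$$
It is the maximal ideal of an Eisenstein series. Let~$R$ be the universal ring for determinants~$(T,D)$ of~$G_{\Q,N}$ which deform~$(1+\chibar,\chibar)$, and which satisfy~$T=1+D$ on the inertia group~$I_v$ for each~$v\mid N$ outside~$\Sigma$. Nothing is imposed at the primes of~$\Sigma$.

\begin{theorem}\label{theorem:main}
The determinant~\eqref{eq:det} induces an isomorphism $R\simeq\T(N)_{\m}$.
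\end{theorem}

There is no condition on class groups or on~$\chibar(\Frob_p)$, and the character~$\chibar$ may be quadratic. Taking~$\Sigma$ large gives the modularity statement.

\begin{cor}\label{cor:modular}
Let~$\Sigma$ be a finite set of primes not containing~$p$, and let~$A$ be a finite local ring of residue characteristic~$p$. Let~$(T,D):G_{\Q}\to A$ be a continuous odd determinant of degree two, unramified outside~$\Sigma$, whose reduction is a sum of two characters. Then there is a Katz modular form~$f$ of weight one over~$A$, of level divisible only by primes in~$\Sigma$, with the following formal Dirichlet series:
$$\sum_{n\ge1}a_n(f)n^{-z}=\prod_{v\notin\Sigma}\bigl(1-T(\Frob_v)v^{-z}+D(\Frob_v)v^{-2z}\bigr)^{-1}.$$
\end{cor}

Taking~$\Sigma$ empty determines when there is Eisenstein torsion in minimal level.

\begin{cor}\label{cor:lift}
Let~$\Sigma=\emptyset$, so that~$N=N_\chi$. Let~$F$ be the field cut out by~$\chi$, and let~$r$ and~$s$ be the dimensions of the~$\chibar^{-1}$- and~$\chibar$-eigenspaces of~$\Cl(F)\otimes k$. Let~$V$ be the space of forms over~$k$ of weight one, level~$N$ and character~$\chibar$ which are killed by a power of~$\m$. Then
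$$\dim V[\m^2]=1+rs.$$
Every form in~$V$ lifts to a form over~$\OL$ of level~$N$ and character~$\chi$ if and only if either~$rs=0$, or~$\chi$ is quadratic and~$r=s=1$.
\end{cor}

For example, the class group of~$\Q(\sqrt{-3299})$ has $3$-rank two, so there is a non-liftable form modulo~$3$ of level~$3299$ at the Eisenstein ideal.

\medskip

For irreducible residual representations, integral $R=\T$ theorems in weight one are due to Calegari and Geraghty~\cite{CG} in minimal level, and to Calegari~\cite{Cal} and Iyengar, Khare and Manning~\cite{IKM} in non-minimal level. These results exclude Eisenstein ideals. At Eisenstein ideals, Berger and Klosin~\cite{BK} and Maksoud~\cite{Mak} prove $R=\T$ theorems in weight one under further hypotheses on~$\chi$. Their Hecke algebras act on ordinary $p$-adic forms or on classical CM forms, and are torsion free. The modularity theorems of~\cite{SW,Pan,DT} for residually reducible representations have coefficients in a $p$-adic field. Such methods also lead to finiteness results for deformation rings (see~\cite{Luo}), but Theorem~\ref{theorem:main} is largely a statement about torsion: unless~$\chi$ is quadratic, every characteristic zero point of~$R$ is reducible. In weight at least two, integral theorems at Eisenstein ideals such as those of~\cite{CE,WWE} use the criterion of Wiles and Lenstra, which applies only to complete intersections. Hsu, Pozzi and Wang-Erickson~\cite{HPW} have recently conjectured an integral $R=\T$ theorem in those weights which excludes no residual representation, and Theorem~\ref{theorem:main} is an analogue in weight one of its Eisenstein part.

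\medskip

The proof uses neither patching nor any earlier modularity lifting theorem. The ring~$R$ is cut out, in a space of matrices of rank at most one, by two square matrices whose determinants lift Stickelberger elements (\S\ref{section:galois}). We show that the ideal of reducibility of such a ring has simple socle as soon as it is finite and non-zero (\S\ref{section:balanced}). The order of the corresponding ideal in the Hecke algebra is given by Serre duality (\S\ref{section:hecke}). Comparing the two proves~$R=\T$ under two conditions: there are no cusp forms in characteristic zero, and neither Stickelberger element divides the other. We arrange both by adding two auxiliary primes to the level, and then remove these primes again.

\section{Balanced Rings}\label{section:balanced}

This section is commutative algebra. We put~$W^{\vee}=\Hom_{\OL}(W,K/\OL)$, and we call a module \emph{finite} if it has finitely many elements.

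Let~$x=(x_1,\dots,x_m)$, $b=(b_1,\dots,b_r)$ and~$c=(c_1,\dots,c_s)$ be columns of variables, of degrees~$0$, $1$ and~$-1$ respectively. Let~$P_j\subset\OL[[x,b,c]]$ consist of the series all of whose monomials have degree~$j$. Then~$P:=P_0$ is a complete Noetherian local ring, with~$P_1=\sum Pb_i$ and~$P_{-1}=\sum Pc_j$. Let~$J\subset P$ be the ideal generated by the~$b_ic_j$, so that~$P/J=\OL[[x]]$.

\begin{df}\label{df:balanced}
Let~$h=(h_1,\dots,h_m)$ be elements of the maximal ideal~$\m_P$. Let~$B\in M_r(P)$ and~$C\in M_s(P)$, with determinants~$\beta$ and~$\gamma$. Put
$$R=P\big/\bigl(h,\ (Bb)_i\,c_j,\ b_i\,(Cc)_j\ :\ i\le r,\ j\le s\bigr),\qquad I=JR,\qquad\Lambda=R/I=P/(J,h).$$
We call this a \emph{balanced presentation} of~$R$ if~$\Lambda$ is free of finite rank over~$\OL$ and~$\Lambda/(\beta,\gamma)$ is finite.
\end{df}

Multiplying the relations by the adjugates of~$B$ and~$C$ shows that~$\beta I=\gamma I=0$.

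\subsection{Duality}
In the simplest case~$m=0$ and~$r=s=1$, we have~$R=\OL[[t]]/(t\beta,t\gamma)$ and~$I\simeq\OL[[t]]/(\beta,\gamma)$. If this last ring is finite, it is a complete intersection, and so its dual is cyclic. The conclusion persists in general, although~$I$ is no longer principal.

\begin{lemma}\label{lemma:duality}
Suppose given a balanced presentation with~$r,s\ge1$.
\begin{enumerate}
\item If~$I$ is finite, then~$I^{\vee}$ is a cyclic $R$-module.
\item Suppose that~$I$ is finite, and that~$B=E_+B^{\circ}$ and~$C=E_-C^{\circ}$ for some square matrices over~$P$. Let~$R^{\circ}$ be the quotient of~$R$ defined by~$(h,B^{\circ},C^{\circ})$. Then every element of~$I$ which is killed by~$\det E_+\det E_-$ maps to zero in~$R^{\circ}$.
\item For any~$n$, one can change~$B$ and~$C$ by matrices with entries in~$\m_P^n$ so that~$I$ becomes finite.
\end{enumerate}
\end{lemma}

\begin{proof}
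We push forward a Koszul complex from the blow-up of~$J$, as in the method of Kempf, Lascoux and Weyman~\cite[Chapter~5]{Wey}. The regular local ring~$S=\OL[[x,t_{ij}]]$ has dimension~$d=1+m+rs$, and it maps onto~$P$ by~$t_{ij}\mapsto b_ic_j$. Let~$\PP=\PP^{r-1}\times\PP^{s-1}$ over~$\OL$, with homogeneous coordinates~$b$ and~$c$. Let~$Y\subset\PP_S$ be the locus where~$(t_{ij})$ is a multiple of~$(b_ic_j)$. It is obtained from the total space of~$\OS(-1,-1)$ by the flat base change~$\OL[t_{ij}]\to S$, and so
\begin{equation}\label{eq:coh}
H^i(Y,\OS(u,u'))=S\otimes_{\OL[t_{ij}]}\bigoplus_{n\ge0}H^i(\PP,\OS(u+n,u'+n)).
\end{equation}
In particular, the sections of~$\OS$, $\OS(1,0)$, $\OS(0,1)$ and~$\OS(1,1)$ are~$P$, $P_1$, $P_{-1}$ and~$J$. Moreover, $Y$ is the zero scheme of a regular section of~$\OS^{rs}/\OS(-1,-1)$ on~$\PP_S$. With~$e=m+r+s$, its dualizing complex relative to~$S$ is therefore~$\OS(1-r,1-s)[e-d]$.

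Consider the bundle of rank~$e$
$$\EE=\OS^m\oplus\OS(1,0)^r\oplus\OS(0,1)^s$$
on~$Y$, and its section~$(h,Bb,Cc)$. Let~$Z$ be the zero scheme of this section, and let~$\KK$ be its Koszul complex, placed in cohomological degrees~$[-e,0]$. The term~$\KK^{-i}$ is a sum of bundles~$\OS(-u,-u')$ with~$0\le u\le r$, $0\le u'\le s$ and~$u+u'\le i$.

By~\eqref{eq:coh}, the terms of~$\KK(1,1)$ have no higher cohomology. The hypercohomology group~$H^0(Y,\KK(1,1))$ is thus the quotient of~$J$ by~$(h)J$ and the elements~$(Bb)_ic_j$ and~$b_i(Cc)_j$. Since~$\dim\Lambda=1$, the sequence~$h$ is regular on~$P/J$, whence~$(h)\cap J=(h)J$. It follows that
\begin{equation}\label{eq:I}
H^0(Y,\KK(1,1))=I.
\end{equation}
Next, \eqref{eq:coh} shows that a bundle~$\OS(-u,-u')$ as above can have higher cohomology only in degree~$r-1$ (if~$u=r$), in degree~$s-1$ (if~$u'=s$), or in degree~$r+s-2$ (if both hold). In each case this degree is less than~$u+u'$. Hence only~$H^0(Y,\KK^0)$ contributes to total degree zero in the hypercohomology spectral sequence of~$\KK$, and
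\begin{equation}\label{eq:cyclic}
P=H^0(Y,\OS)\longrightarrow H^0(Y,\KK)\quad\text{is surjective.}
\end{equation}

If~$Z$ lies in the closed fibre of~$Y\to\Spec S$, then every twist of~$\KK$ has finite hypercohomology, and~$I$ is finite by~\eqref{eq:I}. Conversely, $Z$ maps to~$\Spec R/(\beta,\gamma)$, which is the closed point if~$I$ is finite. Assume that this is the case. The dual of the complex~$\KK$ is~$\KK(r,s)[-e]$, so Grothendieck duality gives
$$R\Gamma(Y,\KK(1,1))\simeq R\Hom_S(R\Gamma(Y,\KK),S)[d].$$
On complexes with finite cohomology, the functor on the right is Matlis duality. Thus~$I$ is dual to~$H^0(Y,\KK)$, and (1) follows from~\eqref{eq:cyclic}.

For (2), let~$\KK^{\circ}$ be the Koszul complex of~$(h,B^{\circ}b,C^{\circ}c)$, whose zero scheme lies in~$Z$. The endomorphism~$1\oplus E_+\oplus E_-$ of~$\EE$ induces a map~$\KK\to\KK^{\circ}$, which is the identity in degree~$0$ and is~$\det E_+\det E_-$ in degree~$-e$. By~\eqref{eq:cyclic}, it is surjective on~$H^0$. The transposed map~$\KK^{\circ}(1,1)\to\KK(1,1)$ is therefore injective on~$H^0$, and it is~$\det E_+\det E_-$ in degree~$0$. By~\eqref{eq:I}, multiplication by this element is an injection~$JR^{\circ}\to I$. This proves (2).

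For (3), let~$Y_h\subset Y$ be the zero scheme of~$h$. The ideal~$J$ defines a Cartier divisor on~$Y$ which contains every closed point, and this divisor meets~$Y_h$ in~$\PP_{\Lambda}$, of dimension~$r+s-1$. So~$\dim Y_h\le r+s$, and the complement~$U$ of the closed fibre in~$Y_h$ has dimension less than~$r+s$. We change the~$r+s$ rows of~$B$ and~$C$ one at a time, so that each new equation is non-zero at every generic point of the subscheme of~$U$ defined by the earlier ones. At the end~$Z\cap U$ is empty, and~$I$ is finite.

To change the $i$th row of~$B$, use prime avoidance to choose~$y\in\m_P$ which vanishes at none of the finitely many points in question. At each of these points, $(Bb)_i+\sum_{j}X^jb_j$ is a non-zero polynomial in~$X$, and the powers of~$y$ take distinct values. So we may put~$X=y^a$ for any large~$a$. The rows of~$C$ are treated in the same way.
\end{proof}

\subsection{A numerical criterion}
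The next proposition takes the place of the criterion of Wiles and Lenstra. The device of perturbing the equations is borrowed from the proof of that criterion in~\cite{dSRS}. In the application, $\T/\ga$ will be a cuspidal Hecke algebra.

\begin{prop}\label{prop:key}
Suppose that~$R$ has a balanced presentation, and that~$R\to\Lambda$ factors through a quotient~$\T$ of~$R$. Let~$\ga$ be an ideal of~$\T$, and assume that:
\begin{enumerate}
\item $I\T$ is finite, and~$(I\T)^{\vee}\simeq\T/\ga$ as $\T$-modules,
\item $\ga$ can be generated by two elements,
\item $\ga\Lambda\subset(\beta,\gamma)\Lambda$,
\item the ideal~$(\beta,\gamma)\Lambda$ is not principal.
\end{enumerate}
Then~$R=\T$.
\end{prop}

\begin{proof}
By (4), neither~$\beta$ nor~$\gamma$ is a unit, so~$r,s\ge1$. Both elements kill~$I\T$, so they lie in~$\ga$ by (1). By (3) and (4), they are linearly independent in~$\ga\otimes_{\T}k$. Hence~$\ga=(\beta,\gamma)\T$ by (2).

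Suppose first that~$I$ is finite. Then~$\overline R=R/(\beta,\gamma)$ is a non-zero finite ring, and~$\#I\le\#\overline R$ by Lemma~\ref{lemma:duality}(1). If~$\mathfrak k\subset I$ is the kernel of~$R\to\T$, then
$$\#\mathfrak k\cdot\#I\T=\#I\le\#\overline R=\#(\mathfrak k\overline R)\cdot\#(\T/\ga)\le\#\mathfrak k\cdot\#I\T .$$
So equality holds throughout: we have~$\#I=\#\overline R$, and~$\mathfrak k$ injects into~$\overline R$. The map~$I\to\overline R$ lands in the maximal ideal, so it is not surjective, and therefore has a non-zero kernel. This kernel meets~$\mathfrak k$ trivially. But~$I^{\vee}$ is cyclic, so~$I$ has simple socle, and any two non-zero submodules of~$I$ meet. Thus~$\mathfrak k=0$.

In general, choose~$n$ so large that~$\m_P^nI\T=0$ and~$\m_P^{n-1}\Lambda\subset(\beta,\gamma)\Lambda$. Let~$R'$ be the ring obtained by changing~$B$ and~$C$ as in Lemma~\ref{lemma:duality}(3). The first condition on~$n$ shows that~$P\to\T$ factors through~$R'$. The second shows, by Nakayama's lemma, that the ideal~$(\beta,\gamma)\Lambda$ is unchanged. Hence~$R'=\T$ by the case already treated. This gives~$\mathfrak k\subset\m_P^nR$ for all large~$n$, and so~$\mathfrak k=0$.
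\end{proof}

\section{Galois Deformations}\label{section:galois}

We need slightly more general levels than those of the introduction. Let~$Q$ be either~$1$, or a prime~$q\notin\Sigma$ with~$q\equiv1\bmod p$ and~$\chi(q)=-1$. From now on we put
$$N_1=\prod_{v\in\Sigma}v,\qquad N_2=Q\cdot\lcm(N_\chi,N_1),\qquad N=N_1N_2 .$$
We call the prime divisors of~$N$ outside~$\Sigma$ \emph{restricted}. We write~$G_v\supset I_v$ for decomposition and inertia groups, and we identify Galois and Dirichlet characters using arithmetic Frobenius.

\subsection{Deformation rings}
Let~$R^{\univ}$ be the universal deformation ring of the determinant~$(1+\chibar,\chibar)$ of~$G_{\Q,N}$. Fix a complex conjugation~$\tau$. Let~$\rho=(\rho_{ij})$, with coefficients in~$A^{\univ}$, be the universal representation of~$G_{\Q,N}$ which lifts~$\rhobar=\diag(1,\chibar)$ and has~$\rho(\tau)=\diag(1,-1)$. Give~$\rho_{ij}(g)$ the degree~$j-i$. The equations defining~$A^{\univ}$ are homogeneous, and so is its maximal ideal. Hence~$A^{\univ}$ is the product of its homogeneous parts~$A^{\univ}_j$. The following is due to Bella\"iche and Chenevier~\cite[\S\S1.3--1.4]{BC}.

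\begin{lemma}\label{lemma:degreezero}
The trace of~$\rho$ induces an isomorphism~$R^{\univ}\simeq A^{\univ}_0$.
\end{lemma}

\begin{proof}
The target is topologically generated by the~$\rho_{ii}(g)$, which are~$(T(g)\pm T(\tau g))/2$, and by the products~$\rho_{12}(g)\rho_{21}(g')=\rho_{11}(gg')-\rho_{11}(g)\rho_{11}(g')$. So the map is surjective.

Let~$R_0$ be a finite quotient of~$R^{\univ}$. The idempotents~$(1\pm\tau)/2$ make~$R_0[G_{\Q,N}]/\ker T$ a generalized matrix algebra, with off-diagonal modules~$\mathcal B$ and~$\mathcal B'$, say. By \emph{loc.~cit.}, it embeds, compatibly with traces, in the~$2\times2$ matrices over the graded ring~$R_0\oplus\bigoplus_{j>0}(\Sym^j\mathcal B\oplus\Sym^j\mathcal B')$. The quotient of this ring by a high power of its homogeneous maximal ideal still contains~$R_0$, and it carries a lift of~$\rhobar$ with trace~$T$. So the kernel of our map vanishes in every~$R_0$.
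\end{proof}

Let~$v$ be restricted. The characters~$\chibar^{\pm1}|_{G_v}$ are neither trivial nor cyclotomic, so they have no cohomology in any degree. Every lift of~$\rhobar|_{G_v}$ is therefore conjugate to a sum~$\lambda_v\oplus\lambda'_v$ of characters lifting~$1$ and~$\chibar$. If~$\chibar(g)\neq1$, then~$\lambda_v(g)$ and~$\lambda'_v(g)$ are determined by~$T(g)$ and~$D(g)$ through Hensel's lemma, and such~$g$ generate~$G_v$. The universal~$\lambda_v$ and~$\lambda'_v$ thus take values in~$R^{\univ}$.

\begin{df}
Let~$R=R_{\Sigma,Q}$ be the largest quotient of~$R^{\univ}$ over which~$\lambda_v$ is unramified for every restricted~$v$. Let~$A=A^{\univ}\otimes_{R^{\univ}}R$, so that~$A_0=R$.
\end{df}

The ring~$R_{\Sigma,1}$ is the ring of the introduction. Indeed, $T=1+D$ means that~$(\lambda_v-1)(\lambda'_v-1)=0$, and for~$v\mid N_\chi$ the group~$I_v$ is generated by elements on which~$\lambda'_v-1$ is a unit.

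Let~$\Delta_i$ be the maximal $p$-quotient of~$(\Z/N_i)^{\times}$. The largest quotient of~$A$ over which~$\rho$ is diagonal is
$$\Lambda=\OL[\Delta_1\times\Delta_2].$$
Over it we have~$\rho=\diag(\psi_1,\psi_2)$, where~$\psi_1$ and~$\psi_2\chi^{-1}$ are the tautological characters with values in~$\Delta_1$ and~$\Delta_2$. Put~$\psi=\psi_1/\psi_2$.

For~$v\mid N$, let~$n_v$ be the $p$-part of~$v-1$, and choose~$\sigma_v\in I_v$ whose image in~$\Z_v^{\times}$ generates the subgroup of order~$n_v$. When~$Q=q$, we put
$$\delta=D(\sigma_q),\qquad\Nm=1+\delta+\dots+\delta^{n_q-1},$$
and a star on a ring denotes its quotient by~$\Nm$. The ring~$\Lambda^*$ is reduced and free over~$\OL$, and~$\psi_2$ is ramified at~$q$ at each of its $\Kbar$-points. Setting~$\delta=1$ makes~$\rho$ unramified at~$q$, so
\begin{equation}\label{eq:control}
R_{\Sigma,q}/(\delta-1)=R_{\Sigma,1},\qquad R^*_{\Sigma,q}/(\delta-1)=R_{\Sigma,1}/n_q .
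\end{equation}

\subsection{Presentations}
Let~$\Gamma=(\Z/N_2)^{\times}$ be the Galois group of~$H=\Q(\mu_{N_2})$. Let~$\mathcal X$ be the Galois group of the maximal abelian pro-$p$ extension of~$H$ unramified outside~$N$. It is the $p$-part of the ray class group modulo the product of the primes above~$N$. Define~$\Theta\in\Q_p[\Gamma]^-$ by
$$\eta(\Theta)=L(0,\eta^{-1})\prod_{v\mid N}\bigl(1-\eta^{-1}(v)v\bigr)$$
for all odd characters~$\eta$ of~$\Gamma$, where~$\eta^{-1}$ is taken to be primitive on the right. None of these values is zero.

\begin{fact}\label{fact:DK}
The element~$\Theta$ lies in~$\Z_p[\Gamma]^-$ and generates the Fitting ideal of~$\mathcal X^-$.\footnote{This is a case of a theorem of Dasgupta and Kakde~\cite[Theorem~3.3]{DK}. As~$p$ is unramified in~$H$, their depletion set is~$\{\infty\}$, and the minus $p$-part of their Selmer module is the Pontryagin dual of~$\mathcal X^-$. For the smoothing set, take the primes dividing~$N$ together with two primes which are~$1$ modulo~$N$ and~$2$ modulo~$p$. These two primes do not change~$\mathcal X$, and they change~$\Theta$ by a unit. The theorem says that the dual of~$\mathcal X^-$, with the contragredient action, has a square presentation and Fitting ideal~$(\Theta^{\#})$, where~$\#$ inverts group elements. Transposing the presentation gives the statement here.}
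\end{fact}

Put~$\Theta_{\pm}=\psi^{\pm1}(\Theta)\in\Lambda$. These are non-zero-divisors in~$\Lambda$, and also in~$\Lambda^*$. Presentations of pseudo-deformation rings as rings of invariants are studied in general by Wang-Erickson~\cite{WE}. The special feature of our problem is that, in each degree, there are no more relations than generators.

\begin{prop}\label{prop:presentation}
Let~$r=\dim H^1(G_{\Q,N},\chibar^{-1})$ and~$s=\dim H^1(G_{\Q,N},\chibar)$. There is a graded isomorphism
$$A\simeq\OL[[x,b,c]]/(h,Bb,Cc),$$
where~$B$ and~$C$ have entries in~$\m_P$, whose degree zero part is a balanced presentation of~$R$ with~$R/I=\Lambda$. Moreover,
$$\beta\Lambda=\Fitt_{\Lambda}(A_1/IA_1)=\Theta_+\Lambda,\qquad\gamma\Lambda=\Fitt_{\Lambda}(A_{-1}/IA_{-1})=\Theta_-\Lambda .$$
If~$Q=q$, the same holds for~$A^*$, $R^*$ and~$\Lambda^*$.
\end{prop}

\begin{proof}
Let~$W$ be one of~$k$, $\chibar$, $\chibar^{-1}$, and write~$h^i$ for~$\dim H^i$. We claim that
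\begin{equation}\label{eq:euler}
h^2(G_{\Q,N},W)\le h^1(G_{\Q,N},W).
\end{equation}
Let~$\mathcal N$ be the kernel of~$G_{\Q,Np}\to G_{\Q,N}$. There is an exact sequence
$$0\to H^1(G_{\Q,N},W)\to H^1(G_{\Q,Np},W)\to\Hom_{G_{\Q}}(\mathcal N,W)\to H^2(G_{\Q,N},W)\to H^2(G_{\Q,Np},W).$$
The middle term embeds in~$H^1(I_p,W)^{G_p}$, which has dimension~$1+h^2(G_p,W)$ by the local Euler characteristic formula. Here~$h^2(G_p,W)=0$, because~$W$ is unramified and~$p$ is odd. The global formula gives~$h^2-h^1=-1$ for~$G_{\Q,Np}$ in all three cases, and~\eqref{eq:euler} follows.

Choose a graded surjection~$\OL[[x,b,c]]\to A^{\univ}$ with as few variables as possible, and let~$\gJ$ be its kernel. There are~$m=2h^1(G_{\Q,N},k)$, $r$ and~$s$ variables of degrees~$0$, $1$ and~$-1$. Lift the~$\rho_{ij}(g)$, continuously in~$g$, to series of degree~$j-i$. The failure of these lifts to be multiplicative is a $2$-cocycle with values in~$M_2(\gJ\otimes k)$, whose~$(i,j)$ entry has degree~$j-i$. (Here~$\gJ\otimes k$ is~$\gJ$ modulo the maximal ideal.) By the usual obstruction argument~\cite[\S1.6]{Maz}, this cocycle embeds the dual of~$\gJ\otimes k$ in~$H^2(G_{\Q,N},\mathrm{ad}\,\rhobar)$. The condition on~$\rho(\tau)$ does not affect the argument, since it can always be restored by conjugation. By~\eqref{eq:euler}, the space~$\gJ\otimes k$ is concentrated in degrees~$0$, $1$, $-1$, where it has dimension at most~$m$, $r$, $s$.

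Modulo~$(b,c)$, the ring~$A^{\univ}$ becomes~$\OL[\Delta_2\times\Delta_2]$. This is a complete intersection, with two variables and two relations~$(1+X)^{n_v}-1$ for each~$v\mid N$ with~$n_v>1$. For the restricted primes among these, we may therefore take
$$x_v=\lambda_v(\sigma_v)-1,\qquad x'_v=\lambda'_v(\sigma_v)-1$$
to be among the variables~$x$. The elements~$(1+x_v)^{n_v}-1$ and~$(1+x'_v)^{n_v}-1$ lie in~$\gJ$. They are linearly independent in~$\gJ\otimes k$, as one sees modulo~$(b,c)$. Complete them to a set of~$m+r+s$ generators of~$\gJ$, with~$m$, $r$, $s$ of degrees~$0$, $1$, $-1$. To pass to~$A$, replace each~$(1+x_v)^{n_v}-1$ by its factor~$x_v$. To pass to~$A^*$, also divide~$(1+x'_q)^{n_q}-1$ by~$x'_q$. This gives presentations of the stated shape. The entries of~$B$ and~$C$ lie in~$\m_P$ because the number of variables was minimal.

The $\Lambda$-module~$A_1/IA_1$ is the quotient of~$\Lambda^r$ by the rows of~$B$, so its Fitting ideal is~$\beta\Lambda$. Now let~$W$ be any finite $\Lambda$-module. A linear map~$A_1/IA_1\to W$ is the same as an upper triangular representation over~$\Lambda\oplus W$ with diagonal~$(\psi_1,\psi_2)$, whose corner entry lies in~$W$ and vanishes on~$\tau$. Since~$\psi(\tau)=-1$, we get
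$$\Hom_{\Lambda}(A_1/IA_1,W)=H^1(G_{\Q,N},W(\psi))=\Hom_{\Gamma}(\mathcal X,W(\psi)).$$
In the second step we use that~$\tau$ is central in~$\Gamma$ and acts by~$-1$, so that~$H^*(\Gamma,W(\psi))=0$. Thus~$A_1/IA_1=\mathcal X^-\otimes_{\Z_p[\Gamma],\psi}\Lambda$, whose Fitting ideal is~$\Theta_+\Lambda$ by Fact~\ref{fact:DK}. The same argument applies in degree~$-1$, and over~$\Lambda^*$. In particular, the presentations are balanced.
\end{proof}

\subsection{Adding a prime}\label{section:ell}
Let~$\ell\nmid N$ be a prime with~$\ell\equiv-1\bmod p$ and~$\chi(\ell)=-1$. We use a dash for objects attached to~$\Sigma'=\Sigma\cup\{\ell\}$. Thus~$N'=N\ell^2$ and~$\Lambda'=\Lambda$, and
\begin{equation}\label{eq:theta}
\Theta'_{\pm}=(1-\psi^{\mp1}(\ell)\,\ell)\,\Theta_{\pm}.
\end{equation}

Any lift~$\rho$ of~$\rhobar|_{G_\ell}$ is tame. Choose generators~$\phi,\sigma$ of the tame quotient of~$G_\ell$ with~$\phi\sigma\phi^{-1}=\sigma^{\ell}$. Let~$\alpha_1\equiv1$ and~$\alpha_2\equiv-1$ be the roots of~$X^2-T(\phi)X+D(\phi)$. In a basis of eigenvectors for~$\phi$, write
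$$\rho(\phi)=\begin{pmatrix}\alpha_1&0\\0&\alpha_2\end{pmatrix},\qquad\rho(\sigma)=\begin{pmatrix}*&\nu_+\\ \nu_-&*\end{pmatrix}.$$
As~$p\nmid\ell-1$, we have~$D(\sigma)=1$. So~$\rho(\sigma)^{\ell}$ differs from~$u(T(\sigma))\rho(\sigma)$ by a scalar, where~$u\in\Z[X]$ is defined by~$u(z+z^{-1})=(z^{\ell}-z^{-\ell})/(z-z^{-1})$. The relation between~$\phi$ and~$\sigma$ now gives
\begin{equation}\label{eq:local}
e_+\nu_+=e_-\nu_-=0,\qquad\text{where}\quad e_{\pm}=(\alpha_1/\alpha_2)^{\pm1}-u(T(\sigma)).
\end{equation}
The elements~$e_{\pm}$ depend only on~$(T,D)$. If~$\nu_+=\nu_-=0$, then~$\rho(\sigma)^{\ell-1}=1$, so~$\rho$ is unramified. For unramified~$\rho$ we have~$e_{\pm}=(\alpha_1/\alpha_2)^{\pm1}-\ell$.

\begin{lemma}\label{lemma:galoisdescent}
Let~$Q=q$, and suppose that the kernel of~$R'^*\to\Lambda^*$ is finite. Then every element of~$R'^*$ which is killed by~$e_+e_-$ maps to zero in~$R^*$.
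\end{lemma}

\begin{proof}
Over~$A'^*$, take as eigenvectors the projections of the standard basis vectors to the eigenspaces of~$\rho(\phi)$. Then~$\nu_{\pm}$ is homogeneous of degree~$\pm1$, and~$A^*=A'^*/(\nu_+,\nu_-)$. Present~$A'^*$ as in Proposition~\ref{prop:presentation}, and lift~$e_{\pm}$ to~$P$ and~$\nu_{\pm}$ to~$P_{\pm1}$. By~\eqref{eq:local}, there are~$a_i\in P$ with
$$e_+\nu_+\equiv\sum a_i(Bb)_i\mod(h,Cc).$$
We claim that some~$a_i$ is a unit. The module~$A^*_1/IA^*_1$ is the quotient of~$(\Lambda^*)^r$ by the rows of~$B$ and the row of coefficients of~$\nu_+$. Its Fitting ideal~$\Theta_+\Lambda^*$ is therefore generated by~$\beta$ and by the determinants~$\beta_i$ obtained on replacing the $i$th row of~$B$ with this new row. The congruence above gives~$e_+\beta_i=a_i\beta$ in~$\Lambda^*$. On the other hand, $e_+=\psi(\ell)-\ell$ in~$\Lambda^*$, so~\eqref{eq:theta} gives
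$$\beta\Lambda^*=\Theta'_+\Lambda^*=e_+\Theta_+\Lambda^*=(e_+,a_1,\dots,a_r)\,\beta\Lambda^* .$$
Since~$\beta\Lambda^*\ne0$ and~$e_+$ is not a unit, the claim follows from Nakayama's lemma.

We may thus assume that~$e_+\nu_+$ is one of the relations~$(Bb)_i$, and likewise that~$e_-\nu_-$ is one of the~$(Cc)_j$. Dividing these two relations by~$e_+$ and~$e_-$ gives a presentation of~$A^*$. An element killed by~$e_+e_-$ vanishes in~$\Lambda^*$, where~$e_{\pm}$ are non-zero-divisors. So Lemma~\ref{lemma:duality}(2) applies to it, with~$E_{\pm}$ diagonal of determinant~$e_{\pm}$.
\end{proof}

\section{Hecke Algebras}\label{section:hecke}

We keep the levels of~\S\ref{section:galois}, define~$\m$ by the same formulas as in the introduction, and put
$$\T=\T_{\Sigma,Q}=\T(N)_{\m},\qquad\M=H^0(X_1(N),\omega\otimes K/\OL)_{\m}.$$
We use the model of~$X_1(N)$ on which the cusp~$\infty$ is rational. Both~$R$ and~$\T$ commute with finite extensions of~$\OL$. If~$Q=q$, then~$(\Z/q)^{\times}$ acts freely on~$X_1(N)$, cusps included, because~$N/q\ge5$. The element~$\delta$ acts on~$\M$ as a generator of the Sylow $p$-subgroup~$\Delta$ of this group.

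\begin{lemma}\label{lemma:pairing}
The pairing~$(t,f)\mapsto a_1(tf)$ identifies~$\M$ with~$\T^{\vee}$.
\end{lemma}

\begin{proof}
As~$\T$ acts faithfully, it suffices to show that no non-zero form has a constant Fourier expansion. Otherwise there would be such a form over~$k$. Its $(p-1)$st power would be a non-zero multiple of the Hasse invariant. But the Hasse invariant has simple zeros, and~$p-1>1$.
\end{proof}

\subsection{Changing the weight and the level}
By~\eqref{eq:det} and the Chebotarev density theorem, $\T(N)$ is generated by the diamond operators and the Hecke operators at primes other than~$p$. We regard~$\m$ as a maximal ideal of the polynomial ring~$\HH$ on these operators. For~$j\ge1$, put~$\kappa=1+(p-1)p^j$ and~$M_\kappa=H^0(X_1(N),\omega^{\kappa})_{\m}$. The $p^j$th power of the Hasse invariant lifts to a form modulo~$p^j$ with Fourier expansion~$1$, and forms of weight~$\kappa$ lift to characteristic zero~\cite[\S1.7]{Katz}. Multiplication by this form gives an $\HH$-linear injection
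\begin{equation}\label{eq:hasse}
\M[p^j]\hookrightarrow M_\kappa/p^j .
\end{equation}

\begin{lemma}\label{lemma:surjection}
The space~$M_\kappa\otimes\Kbar$ has a basis of eigenforms for~$\HH$. The determinant~\eqref{eq:det} induces a surjection~$R\to\T$, and~$U_v=0$ in~$\T$ for all~$v\in\Sigma$.
\end{lemma}

\begin{proof}
Let~$f$ be a newform of weight~$\kappa$, cuspidal or Eisenstein, which contributes to~$M_\kappa$. After an extension of scalars, its Galois representation~$\rho_f$ is conjugate to a lift of~$\rhobar$. The oldforms of level~$N$ attached to~$f$ span a space~$\bigotimes_{v\mid N}V_v$ with~$\dim V_v=1+\ord_v(N)-c_v$, where~$c_v$ is the exponent of~$v$ in the level of~$f$. The characteristic polynomial of~$U_v$ on~$V_v$ has the form
$$X^{i_v}\det\bigl(X-\Frob_v\mid(\rho_f)_{I_v}\bigr),$$
and~$c_v=2-\dim(\rho_f)_{I_v}+\mathrm{Sw}_v$, where~$\mathrm{Sw}_v$ is the Swan conductor.\footnote{See~\cite[\S\S4.6--4.7]{Miy} for oldforms and Eisenstein series, and~\cite[Th\'eor\`eme~A]{Car} for the conductor and the Euler factors of~$\rho_f$.} The Swan conductor of~$\rho_f$ is that of~$\chibar$. By the choice of~$N$, we have~$\ord_v(N)=2+\mathrm{Sw}_v$ for~$v\in\Sigma$, and~$\ord_v(N)=1+\mathrm{Sw}_v$ for restricted~$v$. So~$i_v=1$ in the first case and~$i_v=0$ in the second.

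Eigenvalues of Frobenius are units. For~$v\in\Sigma$, the part of~$V_v$ belonging to~$\m$ is therefore a line, on which~$U_v=0$. For restricted~$v$, we have~$\rho_f|_{G_v}=\lambda_v\oplus\lambda'_v$, and~$\lambda'_v$ contributes no eigenvalue congruent to~$1$. So~$\lambda_v$ is unramified, and the part of~$V_v$ belonging to~$\m$ is a line, on which~$U_v=\lambda_v(\Frob_v)$. This proves the first claim.

The image~$\T_\kappa$ of~$\HH$ in~$\mathrm{End}(M_\kappa)$ is thus reduced. By Chebotarev, the~$\rho_f$ define a determinant over~$\T_\kappa$, and the relations just found hold in~$\T_\kappa$. By~\eqref{eq:hasse} and Lemma~\ref{lemma:pairing}, the ring~$\T_\kappa$ maps onto~$\T/p^j$, and its determinant maps to~\eqref{eq:det}. Since~$j$ is arbitrary, the same relations hold in~$\T$. They show that~$R^{\univ}\to\T$ factors through~$R$, and that its image contains every~$U_v$.
\end{proof}

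The computation in the next lemma is the familiar one from level raising (cf.~\cite[Chapter~2]{Wil95}).

\begin{lemma}\label{lemma:heckedescent}
Let~$Q=q$.
\begin{enumerate}
\item Let~$\ell$ be as in~\S\ref{section:ell}. If~$y\in R'$ vanishes in~$\T^*$, then~$e_+e_-y$ vanishes in~$\T'^*$.
\item If~$y\in R_{\Sigma,q}$ vanishes in~$\T_{\Sigma,1}$, then it vanishes in~$\T_{\Sigma,q}/(\delta-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group~$(\Z/\ell^2)^{\times}$ has order prime to~$p$, so the forms in~$\M'$ and~$M'_\kappa$ have level~$\Gamma_1(N)\cap\Gamma_0(\ell^2)$. Let~$\Tr$ be the trace from this level to~$\Gamma_1(N)$. It is compatible with~\eqref{eq:hasse}, and it commutes with the operators away from~$\ell p$. By Chebotarev, it is an $R'$-linear map~$\M'\to\M$. If~$f\in\M'[\Nm]$, then~$\Tr(yf)=y\Tr(f)=0$. So, for (1), it suffices to show that~$e_+e_-$ kills the kernel of~$\Tr$. Put~$(Vf)(z)=f(\ell z)$ and
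$$\iota=1-VT_\ell+\ell^{\kappa-1}V^2\langle\ell\rangle:M_\kappa\to M'_\kappa .$$
By~\eqref{eq:hasse}, it is enough to prove that~$\iota\circ\Tr=(1-\ell^{-1})e_+e_-$ on~$M'_\kappa$, and we may check this on eigenforms~$f$.

If~$\rho_f$ is ramified at~$\ell$, then~$\Tr f=0$. Also one of~$\nu_{\pm}$ is non-zero, so~$e_+e_-f=0$ by~\eqref{eq:local}. Otherwise, since~$U_\ell f=0$, we have~$f=\iota f_0$ for an eigenform~$f_0$ of level~$N$. Put~$a=\alpha_1+\alpha_2$ and~$d=\alpha_1\alpha_2$. The traces of~$f_0$, $Vf_0$ and~$V^2f_0$ are the multiples of~$f_0$ by
$$\ell(\ell+1),\qquad\ell a/d,\qquad\bigl(a^2-(1+\ell^{-1})d\bigr)/d^2 .$$
Hence~$\Tr f=(1-\ell^{-1})\bigl((\ell+1)^2-\ell a^2/d\bigr)f_0=(1-\ell^{-1})e_+e_-f_0$, as required.

For (2), the forms in~$\M[\delta-1]$ have level~$\Gamma_1(N/q)\cap\Gamma_0(q)$, and it suffices to show that the trace to~$\Gamma_1(N/q)$ is injective on them. We use~\eqref{eq:hasse} at this level. An eigenform~$f$ of weight~$\kappa$ has both~$\lambda_q$ and~$\lambda'_q$ unramified. So~$f=\iota f_0$, where now~$\iota=1-V\alpha_2$, and~$V$ and~$\alpha_i$ are defined with~$q$ in place of~$\ell$. We find that~$\iota\circ\Tr=q-\alpha_2/\alpha_1$. This is congruent to~$2$ modulo~$\m$, and so is invertible.
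\end{proof}

\subsection{Cusp forms}
In this subsection we assume that~$Q=q$ and that~$\OL$ contains the $N$th roots of unity, and we fix an isomorphism~$\Kbar\simeq\C$. Put~$\M^*=\M[\Nm]=(\T^*)^{\vee}$. The cusp forms in~$\M^*$ form a submodule~$(\T^*/\ga)^{\vee}$, for some ideal~$\ga$ of~$\T^*$. The next three lemmas verify the first three conditions of Proposition~\ref{prop:key}. We work modulo~$\Nm$ in order to remove the dihedral forms. A similar use of an auxiliary prime, to avoid trivial zeros, goes back to Wiles~\cite{Wil90}.

\begin{lemma}\label{lemma:serre}
The map~$R^*\to\Lambda^*$ factors through~$\T^*$. The ideal~$I\T^*$ is finite, and its dual is isomorphic to~$\T^*/\ga$.
\end{lemma}

\begin{proof}
A $\Kbar$-point of~$\Lambda^*$ specializes~$\psi_i$ to a Dirichlet character~$\eta_i$ modulo~$N_i$, not necessarily primitive. The Eisenstein series~$E(\eta_1,\eta_2)$ of weight one with coefficients~$a_n=\sum_{uu'=n}\eta_1(u)\eta_2(u')$ is an eigenform of level~$N_1N_2=N$, and it belongs to~$\m$. Since~$\Lambda^*$ is reduced and flat, this proves the first claim.

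The ring~$\T\otimes K$ acts faithfully on classical forms and is generated by operators away from~$N$, so it is reduced. Its points give representations~$\rho$ with finite image, which are irreducible in the case of cusp forms~\cite{DS}. Suppose that~$\rho$ is irreducible, and let~$F$ be the cyclic field cut out by~$\chi$. The group~$\rho(G_F)$ is a $p$-group, so it is abelian because~$p$ is odd. It is not scalar, because~$F/\Q$ is cyclic. Its two eigenlines are permuted by~$G_{\Q}$ through a quadratic character~$\eta\ne1$, and~$\rho\simeq\rho\otimes\eta$. Reducing, we find that~$\eta=\chi$. Thus:
\begin{equation}\label{eq:dihedral}
\text{if~$\rho$ is irreducible, then~$\chi$ is quadratic and~$\rho$ is induced from~$F$.}
\end{equation}
At a point of~$\T^*$, the element~$\rho(\sigma_q)\in\rho(G_F)$ has distinct eigenvalues~$1$ and~$\delta$. If~$\rho$ were irreducible, a Frobenius element at~$q$ would exchange its eigenlines, since~$\chi(q)=-1$. But~$\rho(G_q)$ is abelian. So all points of~$\T^*\otimes K$ are reducible. It follows that~$I\T^*$ and~$\T^*/\ga$ are finite, and that~$I\T^*$ is the torsion submodule of~$\T^*$.

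Let~$\mathcal C$ be the divisor of cusps, and let~$\pi:X_1(N)\to X_1(N)/\Delta$ be the quotient map. Let~$\WW$ and~$\WW_c$ be the kernels of~$\Nm$ on~$\pi_*\omega$ and~$\pi_*\omega(-\mathcal C)$. As~$\pi$ is \'etale, these two direct images are locally free over the group ring of~$\Delta$. Hence~$\WW$ and~$\WW_c$ are vector bundles whose formation commutes with change of coefficients, and~$\delta-1$ identifies~$\pi_*\omega(-\mathcal C)/\Nm$ with~$\WW_c$. By the Kodaira--Spencer isomorphism~$\omega^2\simeq\Omega^1(\mathcal C)$, the Serre dual of~$\WW$ is thus~$\WW_c$, and
$$H^1(\WW)\simeq H^0(\WW_c\otimes K/\OL)^{\vee}.$$
The correspondences defining~$\HH$ commute with~$\Delta$, so they act on both sides, and each is adjoint to its transpose. The Atkin--Lehner operator~$w_N$ is invertible since~$p\nmid N$. It normalizes~$\Delta$, and it conjugates each correspondence to its transpose (cf.~\cite[\S3.2]{CG}). After composing with~$w_N$, we obtain an $\HH$-linear isomorphism~$H^1(\WW)_{\m}\simeq\T^*/\ga$. This module is finite, so there is an exact sequence
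$$0\to H^0(\WW)_{\m}\otimes K/\OL\to\M^*\to H^1(\WW)_{\m}\to0 .$$
Its last term is therefore dual to the torsion submodule of~$\T^*$.
\end{proof}

\begin{lemma}\label{lemma:two}
The ideal~$\ga$ can be generated by two elements.
\end{lemma}

\begin{proof}
Restriction to the cusps embeds~$\ga^{\vee}$ in~$H^0(\mathcal C,\omega)\otimes K/\OL$. So it suffices to show that~$H^0(\mathcal C,\omega/\varpi)[\m]$ has dimension at most two. The restriction of a form~$f$ to~$\mathcal C$ is described by the function~$\varphi(a,c)=a_0(f|_1g)$, where~$g\in\mathrm{SL}_2(\Z)$ has first column~$(a,c)$. In this way, $H^0(\mathcal C,\omega)$ is the module of $\OL$-valued functions of~$c\in\Z/N$ and~$a\in(\Z/\gcd(c,N))^{\times}$ with~$\varphi(-a,-c)=-\varphi(a,c)$. The usual coset representatives give
$$T_v\varphi(a,c)=\varphi(a,vc)+\varphi(v^{-1}a,c),\qquad U_v\varphi(a,c)=\frac1v\sum_{i=0}^{v-1}\varphi(a+ic,vc).$$
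In the second formula~$a$ and~$c$ are coprime integers, and~$\varphi(va',vc')$ means~$v\varphi(a',c')$.

Now let~$\varphi$ be $k$-valued and killed by~$\m$. The substitution~$c\mapsto-c$ commutes with~$\HH$, so we may assume that~$\varphi$ is even or odd in~$c$. Comparing~$T_v$ for primes~$v\equiv\pm u\bmod N$, we find that
$$\varphi(a,uc)=\theta_1(u)\varphi(a,c),\qquad\varphi(u^{-1}a,c)=\theta_2(u)\varphi(a,c)$$
for all~$u\in(\Z/N)^{\times}$. Here~$(\theta_1,\theta_2)$ is~$(1,\chibar)$ in the even case and~$(\chibar,1)$ in the odd case. So~$\varphi$ is determined by the values~$\varphi(1,d)$ for~$d\mid N$, and such a value vanishes unless~$\theta_2$ is defined modulo~$d$ and~$\theta_1$ is defined modulo~$N/d$. Let~$d$ satisfy these conditions, let~$v\mid N$, and let~$u_v\in\{0,1\}$ be the eigenvalue of~$U_v$. The formula for~$U_v$ shows that
\begin{enumerate}
\item[(a)] if~$v\nmid N/d$, then~$(u_v-\theta_1(v))\,\varphi(1,d)=0$;
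\item[(b)] if~$v\nmid d$, then~$(u_v-\theta_2(v))\,\varphi(1,d)$ is a multiple of~$\varphi(1,vd)$.
\end{enumerate}

Put~$d_0=N_2$ in the even case and~$d_0=N_1$ in the odd case. We claim that, for each~$v\mid N$, it is enough to consider those~$d$ with~$\ord_v(d)=\ord_v(d_0)$. For~$v\in\Sigma$, we have~$u_v=0$, so (a) and (b) reduce us to~$0<\ord_v(d)<\ord_v(N)$. In this range the conditions on conductors allow only~$\ord_v(d_0)$. For restricted~$v\mid N_\chi$, the conditions on conductors suffice by themselves. For~$v=q$, we have~$u_q-\chibar(q)=2$, and we use (b) in the even case and (a) in the odd case. Hence~$\varphi=0$ if~$\varphi(1,d_0)=0$, and each parity contributes at most one dimension.
\end{proof}

\begin{lemma}\label{lemma:constant}
We have~$\ga\Lambda^*\subset(\Theta_+,\Theta_-)\Lambda^*$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:pairing}, the map~$\T^*\to\Lambda^*$ corresponds to a form over~$\Lambda^*$, whose specializations are the~$E(\eta_1,\eta_2)$. It suffices to show that all its constant terms lie in~$(\Theta_+,\Theta_-)$. Indeed, every element of~$(\Lambda^*/(\Theta_+,\Theta_-))^{\vee}\subset\M^*$ is then a cusp form, and so is killed by~$\ga$.

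Let~$f=E(\eta_1,\eta_2)$, let~$a$ and~$c>0$ be coprime, and put~$\ee(y)=\exp(2\pi iy)$. As~$y\to0$, we have~$f(a/c+iy)=i\varphi(a,c)/(cy)+O(1)$. Taking Mellin transforms gives
$$\varphi(a,c)=\frac{c}{2\pi i}\operatorname*{Res}_{z=1}\sum_{u,u'\ge1}\frac{\eta_1(u)\eta_2(u')\,\ee(uu'a/c)}{(uu')^z}.$$
For~$y\in\Q$, let~$\widehat\eta_j(y)$ be the mean value of the periodic function~$n\mapsto\eta_j(n)\ee(ny)$. Split~$u$ and~$u'$ into classes modulo~$cN$, and use that each partial zeta function has residue~$1/(cN)$. We find that the residue above is the constant term at~$z=1$ of~$Z_1+Z_2$, where
$$Z_1(z)=\sum_{u\ge1}\eta_1(u)\,\widehat\eta_2(ua/c)\,u^{-z},\qquad Z_2(z)=\sum_{u\ge1}\eta_2(u)\,\widehat\eta_1(ua/c)\,u^{-z}.$$

We have~$\widehat\eta_j(y)=0$ unless~$N_jy\in\Z$. In that case~$N_j\widehat\eta_j(y)$ is a Gauss sum, and~$\widehat\eta_j(uy)=\eta_j(u)^{-1}\widehat\eta_j(y)$ for~$u$ prime to~$N$. Moreover, $\eta_2$ is primitive at every restricted prime, so~$\widehat\eta_2(y)=0$ if~$N_2y$ is divisible by such a prime. In a non-zero term of~$Z_1$, therefore, $\ord_v(u)$ is prescribed for each~$v\mid N$, and~$\ord_v(u)\ge\ord_v(c)$ for~$v\nmid N$. Hence either~$Z_1$ vanishes for all~$(\eta_1,\eta_2)$, or there is a divisor~$u_0$ of~$c$, depending only on~$(a,c)$, with
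$$Z_1(z)=\eta_1(u_0)\,\widehat\eta_2(u_0a/c)\,u_0^{-z}\,L^N(z,\eta_1/\eta_2).$$
Here~$L^N$ omits the Euler factors at primes dividing~$N$. The same holds for~$Z_2$ with the indices exchanged. So~$\varphi(a,c)$ is a linear combination of the two numbers~$L^N(1,\eta)/(\pi i)$ with~$\eta=(\eta_1/\eta_2)^{\pm1}$, and the coefficients are specializations of fixed elements of~$\Lambda^*$.

Finally, the quotient of~$N_2$ by the conductor of~$\eta$ is squarefree and prime to that conductor. The functional equation therefore takes the form
$$\frac{L^N(1,\eta)}{\pi i}=-\frac1{N_2}\Bigl(\sum_{n\in\Gamma}\eta(n)\,\ee(n/N_2)\Bigr)\,\eta(\Theta).$$
The right side is the specialization of a fixed multiple of~$\Theta_{\pm}$.
\end{proof}

It remains to choose the auxiliary primes.

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Let~$N$ now be the level of the introduction, and let~$\mathfrak k$ be the kernel of the surjection~$R_{\Sigma,1}\to\T_{\Sigma,1}$ of Lemma~\ref{lemma:surjection}. Choose~$j\ge1$ so that~$p^j$ divides neither of the non-zero numbers
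$$L_{\pm}=L(0,\chi^{\pm1})\prod_{v\mid N}(1-\chi^{\pm1}(v)v)\in\OL .$$
Let~$n\ge2j$. By Dirichlet's theorem, there is a prime~$q$ with
$$q\equiv-1\bmod N,\qquad q\equiv1\bmod p^n,$$
and then a prime~$\ell$ with
$$\ell\equiv-1\bmod N,\qquad\ord_p(\ell+1)=j,\qquad\ell\ \text{a primitive root modulo}\ q .$$
We shall show that~$\mathfrak k\subset p^nR_{\Sigma,1}$, which suffices since~$n$ is arbitrary. To do so we may enlarge~$\OL$ to contain the $Nq\ell^2$th roots of unity. Symbols without a dash will refer to~$(\Sigma,q)$, and those with a dash to~$(\Sigma\cup\{\ell\},q)$.

We claim that~$(\Theta'_+,\Theta'_-)\Lambda^*$ is not principal. Write~$\Delta_1\times\Delta_2$ as the product of~$\Delta$ and the factors at primes other than~$q$. The class of~$\ell$ generates~$\Delta$. Given~$\zeta\in1+p^j\Z_p$, send this class to~$\zeta$ and the other factors to~$1$. Since~$p^n$ divides~$1+\zeta+\dots+\zeta^{n_q-1}$, this defines a homomorphism~$\Lambda^*\to\OL/p^n$. It sends~$\psi(\ell)$ to~$-\zeta^{-1}$. It sends~$\Theta_{\pm}$ to an element congruent to~$(1+q)L_{\pm}$ modulo~$p^j$, which is therefore not divisible by~$p^j$.

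Take~$\zeta=-\ell^{-1}$. By~\eqref{eq:theta}, the image of~$\Theta'_+$ is zero, and the image of~$\Theta'_-$ is that of~$(1-\ell^2)\Theta_-$. The latter is non-zero, because~$\ord_p(1-\ell^2)=j$ and~$n\ge2j$. So~$\Theta'_+$ does not divide~$\Theta'_-$. Taking~$\zeta=-\ell$ shows that~$\Theta'_-$ does not divide~$\Theta'_+$. As~$\Lambda^*$ is local, the claim follows.

By Proposition~\ref{prop:presentation} and Lemmas~\ref{lemma:serre}, \ref{lemma:two} and~\ref{lemma:constant}, all the hypotheses of Proposition~\ref{prop:key} now hold for~$R'^*\to\T'^*$. Hence
$$R'^*=\T'^*,$$
and in particular the kernel of~$R'^*\to\Lambda^*$ is finite.

We next remove~$\ell$. Suppose that~$y\in R'^*$ vanishes in~$\T^*$. By Lemma~\ref{lemma:heckedescent}(1), we have~$e_+e_-y=0$ in~$\T'^*=R'^*$. So~$y$ vanishes in~$R^*$ by Lemma~\ref{lemma:galoisdescent}. Since~$R'^*\to R^*$ is surjective, it follows that~$R^*=\T^*$.

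Finally we remove~$q$. Let~$y\in R_{\Sigma,q}$ lift an element of~$\mathfrak k$. By Lemma~\ref{lemma:heckedescent}(2), it vanishes in~$\T^*/(\delta-1)$. By~\eqref{eq:control}, this ring is
$$R^*/(\delta-1)=R_{\Sigma,1}/n_q .$$
Since~$p^n$ divides~$n_q$, we conclude that~$\mathfrak k\subset p^nR_{\Sigma,1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:modular}]
Let~$\OL$ be the ring of Witt vectors of the residue field of~$A$. Katz forms can be twisted by an $\OL$-valued Dirichlet character of conductor prime to~$p$, since its Gauss sum is a unit. So we may assume that the residual determinant is~$(1+\chibar,\chibar)$. Theorem~\ref{theorem:main} then gives a homomorphism~$\T\to A$, which kills~$U_v$ for~$v\in\Sigma$ by Lemma~\ref{lemma:surjection}. By Lemma~\ref{lemma:pairing}, we have~$\Hom_{\OL}(\T,A)=H^0(X_1(N),\omega\otimes A)_{\m}$, and we take~$f$ to be the form corresponding to this homomorphism.
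\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lift}]
Let~$\T_\chi$ be the largest quotient of~$\T=R$ over which~$D=\chi$. Then~$V=\Hom_{\OL}(\T_\chi,k)$, and all forms in~$V$ lift if and only if~$\T_\chi$ is torsion free. Every prime dividing~$N$ is restricted, so classes in~$H^1(G_{\Q,N},\chibar^{\pm1})$ are unramified everywhere. Thus~$r$ and~$s$ are the numbers of Proposition~\ref{prop:presentation}. The variables~$x$ in that proposition are the~$x_v$ and~$x'_v$, and~$\T_\chi=R/(x)$. Since~$B$ and~$C$ have entries in~$\m_P$, the~$b_ic_j$ form a basis of the cotangent space of~$\T_\chi/\varpi$. This gives the dimension formula, and shows that~$\T_\chi=\OL$ if~$rs=0$.

Suppose that~$rs>0$. If~$\chi$ is not quadratic, the non-zero ideal~$I\T_\chi$ is torsion by~\eqref{eq:dihedral}. Let~$\chi$ be quadratic, so that~$r=s$. By~\eqref{eq:dihedral}, we have~$T(\tau g)=0$ in~$\T_\chi\otimes K$ for all~$g\in G_F$. If~$\T_\chi$ is torsion free, then~$\rho_{11}=\rho_{22}$ on~$G_F$, and hence
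$$\rho_{12}(g)\rho_{21}(g')=\rho_{12}(g')\rho_{21}(g)\qquad(g,g'\in G_F).$$
When~$g$ and~$g'$ have independent images in~$\Cl(F)/p$, this is a non-trivial linear relation among the~$b_ic_j$ in the cotangent space. So~$r=1$.

Conversely, suppose that the $p$-part of~$\Cl(F)$ is cyclic, of order~$n$. The maximal unramified pro-$p$ extension of~$F$ is then cyclic of degree~$n$, and the determinant over~$\T_\chi$ factors through a dihedral group~$\langle g,\tau\rangle$ of order~$2n$. The trace vanishes on reflections, and~$T(g^i)T(g^j)=T(g^{i+j})+T(g^{i-j})$. So~$\T_\chi$ is spanned over~$\OL$ by the~$(n+1)/2$ elements~$T(g^i)$ with~$0\le i<n/2$. It has~$(n+1)/2$ distinct $\Kbar$-points, given by inducing the characters of~$\langle g\rangle$. It is therefore free over~$\OL$.
\end{proof}

\begin{remark}
We prove nothing for~$p=2$. Oddness of~$p$ is used to define the grading, in the inequality~\eqref{eq:euler}, and in Lemma~\ref{lemma:pairing}, among other places.
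\end{remark}

\begin{remark}
At the primes of~$\Sigma$ we allow all ramification and take~$U_v=0$, which is what Corollary~\ref{cor:modular} requires. We have not treated the intermediate levels of~\cite{HPW}, where~$v$ exactly divides~$N$ and the deformation problem includes a choice of eigenvalue for~$U_v$.
\end{remark}

\end{document}
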